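\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title[Log-log law for the biharmonic NLS]{The Log-Log Blow-up Law for the Mass-Critical Biharmonic NLS on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study singularity formation for the focusing mass-critical biharmonic equation
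\[
i\partial_tu=\partial_x^4u-|u|^8u,\quad x\in\R.
\]
We show that all $H^2$ solutions with negative energy and mass slightly above that of the ground state blow up at a finite time $T$, with no assumption of symmetry or decay. They concentrate exactly one ground state, at the scale
\[
\lambda(t)\sim\left(\frac{2\pi(T-t)}{\log|\log(T-t)|}\right)^{1/4}.
\]
This regime is stable, and any other finite-time blow-up in the same mass range satisfies $\|\partial_x^2u(t)\|_{L^2}\gtrsim(T-t)^{-1}$. In dimension one, this answers the question of Baruch, Fibich and Mandelbaum on the correction to the quartic-root rate. The proof rests on a spectral property, which we establish although the ground state changes sign and is not explicit.
\end{abstract}

\maketitle

\section{Introduction and main result}

The subject of this paper is the focusing mass-critical biharmonic nonlinear Schr\"odinger equation on the line,
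\begin{equation}\label{eq:bnls}
\begin{cases}
i\partial_tu=\partial_x^4u-|u|^8u,\\
u(0)=u_0\in H^2(\R).
\end{cases}
\end{equation}
The map $u\mapsto\lambda^{1/2}u(\lambda^4t,\lambda x)$ sends solutions to solutions with the same $L^2$ norm, and the flow preserves
\[
M(u)=\|u\|_{L^2}^2,\qquad E(u)=\frac12\|\partial_x^2u\|_{L^2}^2-\frac1{10}\int_\R|u|^{10}dx.
\]

Schr\"odinger equations with fourth-order dispersion go back to Karpman \cite{Karpman}. Fibich, Ilan and Papanicolaou \cite{FIP} showed that solutions of \eqref{eq:bnls} are global when $M(u_0)<M_Q:=M(Q)$, and observed collapse numerically above this value. Here $Q$ is the ground state: the even solution of
\begin{equation}\label{eq:Q}
Q''''+Q=Q^9,\qquad Q(0)>0,
\end{equation}
which gives equality in the sharp Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
\int_\R|u|^{10}dx\le5M_Q^{-4}\|u\|_{L^2}^8\|u''\|_{L^2}^2.
\end{equation}

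The first problem raised by these simulations is to prove that collapse occurs. For the mass-critical equation in dimension $N\ge2$, Boulenger and Lenzmann \cite{BL} showed that radial solutions of negative energy blow up in finite or infinite time, and L.~Dinh \cite{LD} recently excluded the second possibility. Nguyen and V.~D.~Dinh \cite{ND}, whose paper was the starting point of this one, obtained finite-time blow-up without symmetry when the nonlinearity carries a weight $|x|^{-b}$ with $0<b<\min\{4,N/2\}$. These proofs need the symmetry or the weight to confine the concentration to the origin, and they do not apply to \eqref{eq:bnls}. They proceed by contradiction and do not describe the singularity.

The second problem is to give such a description. Baruch, Fibich and Mandelbaum \cite{BFM} proved the scaling bound $\|\Delta u(t)\|_{L^2}\gtrsim(T-t)^{-1/2}$. From asymptotic analysis and numerics, they predicted that the collapsing core is the ground state and that its width shrinks slightly faster than $(T-t)^{1/4}$. They left open whether the correction is a log-log term \cite[Section~1.1]{BFM}.

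For the second-order NLS, log-log solutions were constructed by Perelman \cite{Perelman}, and the dynamics near the ground state was described by Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4,MR5} and by Rapha\"el \cite{Raphael}; see Kwak and Kwon \cite{KK} for lower bounds at large mass. That theory uses the pseudo-conformal and Galilean symmetries, both of which \eqref{eq:bnls} lacks. The closest results without them concern the half-wave equation, for which Park \cite{Park} proved blow-up of even negative-energy solutions near the soliton, and Kim, Kwon and Park \cite{KKP} obtained a log-log upper bound. To our knowledge, the literature does not determine the blow-up rate of any solution of the mass-critical biharmonic equation. We solve both problems for \eqref{eq:bnls} near the critical mass.

Since $H^2(\R)$ is an algebra, \eqref{eq:bnls} has a unique maximal solution $u\in C((-T_-,T_+);H^2)$, which depends continuously on $u_0$, and $\|\partial_x^2u(t)\|_{L^2}\to\infty$ at a finite endpoint. We say that $u$ \emph{blows up in the log-log regime} if $T:=T_+<\infty$ and there exist $u^*\in L^2(\R)$ and parameters $\lambda(t)>0$, $\gamma(t)$, $X(t)$ such that, as $t\uparrow T$, the center $X(t)$ converges in $\R$,
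\begin{equation}\label{eq:profile}
u(t)-\frac{e^{i\gamma(t)}}{\lambda(t)^{1/2}}Q\left(\frac{\cdot-X(t)}{\lambda(t)}\right)\longrightarrow u^*\quad\text{in }L^2(\R),
\end{equation}
and
\begin{equation}\label{eq:loglog}
\frac{\|Q''\|_{L^2}^2}{\|\partial_x^2u(t)\|_{L^2}^2}\sim\lambda(t)^4\sim\frac{2\pi(T-t)}{\log|\log(T-t)|}.
\end{equation}
The symbol $\sim$ means that the quotient tends to $1$.

\begin{theorem}[The log-log law]\label{thm:main}
There exist $\alpha_*,c_*>0$ such that the following holds for $u_0\in H^2(\R)$ with $M(u_0)<M_Q+\alpha_*$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $E(u_0)<0$, then $T_+<\infty$ and $u$ blows up in the log-log regime. The same is true backward in time.
\item If $T_+<\infty$, then either $u$ blows up in the log-log regime, or $E(u_0)>0$ and
\[
\|\partial_x^2u(t)\|_{L^2}\ge\frac{c_*}{\sqrt{E(u_0)}\,(T_+-t)}\quad\text{for $t$ close to }T_+.
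\]
\item The data in this mass range whose solutions blow up in the log-log regime form an open subset of $H^2(\R)$.
\end{enumerate}
\end{theorem}

\begin{remark}[Consequences]
By (ii), no solution in this mass range blows up at the self-similar rate. By \eqref{eq:profile}, in the log-log regime $|u(t)|^2\rightharpoonup M_Q\delta_{X(T)}+|u^*|^2$, so the singularity absorbs exactly the critical mass.
\end{remark}

\begin{remark}[Scope]
The theorem concerns dimension one and masses close to $M_Q$. Our proof of the spectral property is specific to the line. We do not construct solutions in the second alternative of (ii).
\end{remark}

The general scheme of the proof is that of Merle and Rapha\"el: modulation around almost self-similar profiles, a local virial estimate based on a spectral property, and a computation of the radiated mass. The dichotomy in (ii) follows the idea of \cite{Raphael}. Three parts of this scheme require different arguments here.

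The first is the spectral property. For the second-order equation, it was proved on the line from the explicit ground state \cite{MR1}, and in low dimensions with numerical assistance \cite{FMR}. We use the monotonicity of $\widehat Q$, due to Lenzmann and Sok \cite{LS}, to show that $Q$ is close to a multiple of the Green function of $\partial_x^4+1$. Together with exact moment identities, this reduces the spectral property to the values of elementary functions at twelve points. No numerical solution of \eqref{eq:Q} is used.

The second is the construction of the profiles. No quadratic phase removes the dilation term from the self-similar equation, but the linear part of that equation is of first order in Fourier variables. At contraction speed $a$, a saddle point at $\xi=e^{-i\pi/4}$ produces radiation of size about $e^{-\pi/(4a)}$. This is the source of the constant $2\pi$.

The third is the mass flux, which we measure in frequency instead of space. The mass of the remainder at low frequencies is almost monotone, and its derivative contains no dispersive term. This gives the decay of the remainder, the sharp law and the strong limit \eqref{eq:profile}, without a separate Liouville theorem.

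As an application, we confirm on the line the numerical observation of \cite[Section~4]{BFM} that the threshold of \cite{FIP} is optimal.

\begin{corollary}[Sharpness of the critical mass]\label{cor:sharp}
For every $c>1$ sufficiently close to $1$, all solutions with data in an $H^2$ neighborhood of $cQ$ blow up in the log-log regime. In particular, $M_Q$ is the sharp mass threshold for global existence, and the standing wave $e^{it}Q$ is strongly unstable.
\end{corollary}

We write $\|\cdot\|$ for the $L^2$ norm and $\cS$ for the Schwartz space, and we set
\[
(u,w)=\operatorname{Re}\int u\overline w,\qquad\widehat u(\xi)=\int e^{-ix\xi}u,\qquad f(u)=|u|^8u,\qquad\Lambda=\tfrac12+x\partial_x.
\]
For $\eps=\eps_1+i\eps_2$ with $\eps_1,\eps_2$ real, let
\[
L\eps=L_+\eps_1+iL_-\eps_2,\qquad L_+=\partial_x^4+1-9Q^8,\qquad L_-=\partial_x^4+1-Q^8,
\]
so that $L_-Q=L_+Q'=0$ and $L_+\Lambda Q=-4Q$. The norm
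\[
\|\eps\|_*^2=\|\eps''\|^2+\int_{-1}^1|\eps|^2
\]
controls $\langle x\rangle^{-3/2}\eps$ and $\langle x\rangle^{-1/2}\eps'$ in $L^\infty$.

Section~\ref{sec:Q} contains the bounds on $Q$, and Section~\ref{sec:spectral} deduces the spectral property. The profiles are built in Section~\ref{sec:profiles}. Sections~\ref{sec:virial} and~\ref{sec:flux} treat the virial estimate and the mass flux. The theorem and the corollary are proved in Sections~\ref{sec:proof} and~\ref{sec:sharp}.

\section{The ground state and its pointwise bounds}\label{sec:Q}

We use the following result from \cite[Theorem~2 and Appendix]{LS}. Inequality \eqref{eq:GN} has optimizers, and up to a constant factor and a translation, each of them has a Fourier transform which is even, nonnegative, and nonincreasing on $(0,\infty)$. We normalize such an optimizer to solve \eqref{eq:Q}, and set
\[
F=Q^9,\qquad I=\int Q=\int F,\qquad\mu=\widehat F/I,\qquad\tau(\xi)=(1+\xi^4)^{-1}.
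\]
Then $\widehat Q=I\tau\mu$. Convolution preserves the class of symmetric decreasing functions, so $\mu$ is nonincreasing on $(0,\infty)$ and $0\le\mu\le1$. The inverse Fourier transform of $\tau$ is $G=g/(2\sqrt2)$, where
\[
g(x)=e^{-|x|/\sqrt2}\Big(\cos\tfrac{|x|}{\sqrt2}+\sin\tfrac{|x|}{\sqrt2}\Big).
\]
It is standard from $Q=G*F$ that $Q$ and its derivatives are $O(e^{-|x|/\sqrt2})$. The Pohozaev identities and the first integral of \eqref{eq:Q} read
\begin{equation}\label{eq:poh}
\|Q''\|^2=\tfrac14M_Q,\qquad\int Q^{10}=\tfrac54M_Q,\qquad Q'Q'''-\tfrac12Q''^2+\tfrac12Q^2-\tfrac1{10}Q^{10}=0.
\end{equation}

\begin{lemma}[Variational characterization]\label{lem:var}
The function $Q$ is unique. If $u\ne0$, $M(u)<M_Q+\alpha_*$ and $E(u)\le\alpha_*\|u''\|^2$, then there are $\lambda,\gamma,X$ such that $\lambda^{1/2}e^{-i\gamma}u(\lambda\cdot+X)-Q$ is $o(1)$ in $H^2$ as $\alpha_*\to0$, uniformly in $u$.
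\end{lemma}

\begin{proof}
We use a cut-and-paste argument, a familiar device for fourth-order variational problems (see \cite{KKV}). Let $\widetilde Q$ be a second normalized optimizer. Its mass is $M_Q$, since the mass determines the sharp constant. Choose $\lambda$ with $\lambda^{1/2}\widetilde Q(0)=Q(0)$. The function equal to $Q$ for $x>0$ and to $\lambda^{1/2}\widetilde Q(\lambda x)$ for $x<0$ lies in $H^2$, and it has mass $M_Q$ and zero energy. It is therefore an optimizer, hence real analytic by its Euler--Lagrange equation. Thus $Q=\lambda^{1/2}\widetilde Q(\lambda\cdot)$, and \eqref{eq:Q} gives $\lambda=1$.

Let $u_n$ satisfy the hypotheses with $\alpha_*\to0$, rescaled so that $\|u_n''\|=\|Q''\|$. Since $\|u_n\|_{L^{10}}\gtrsim1$, a translated subsequence has a weak limit $U\ne0$. The Brezis--Lieb lemma gives $E(U)+E(u_n-U)\le o(1)$, while $M(U)\le M_Q$ and $\limsup M(u_n-U)<M_Q$. By \eqref{eq:GN}, $u_n''\to U''$ in $L^2$, $E(U)=0$ and $M(U)=M_Q$. Hence $u_n\to U$ in $H^2$, and $U=Q$ up to phase and translation.
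\end{proof}

Define
\[
K=\Big(\frac{5M_Q}{8\sqrt2}\Big)^4,\qquad q=K^{-1/8}Q,\qquad\beta=-\frac{Q''(0)}{Q(0)}.
\]
Then $q=KG*q^9$, $\|q''\|^2+\|q\|^2=2\sqrt2$ and $\|q\|^2=8\sqrt2/5$. We also define $\omega\in[0,1]$ by
\[
\omega(x)^2=1+g(2x)-2g(x)^2=1-g(x)^2-g'(x)^2.
\]

\begin{lemma}[Comparison with the Green function]\label{lem:green}
We have $K<3.16$ and $0.6<\beta<0.7$. There is $\eta\in[0,0.16]$ such that
\[
q=\sqrt{1-2\eta^2}\,g+h,\qquad|h|\le\eta\omega,\qquad|h'|\le\eta.
\]
\end{lemma}

\begin{proof}
Testing \eqref{eq:GN} with $e^{-x^2/2}$ gives $M_Q^4\le\frac{15}4\sqrt5\pi^2$, whence $K<3.16$.

For the scalar product $\langle u,w\rangle=(u'',w'')+(u,w)$ we have $\langle u,g(\cdot-x)\rangle=2\sqrt2\,u(x)$ and $\langle g,g\rangle=\langle q,q\rangle=2\sqrt2$. Hence $h=q-q(0)g$ is orthogonal to $g$. If we write $q(0)^2=1-2\eta^2$, then $\langle h,h\rangle=4\sqrt2\eta^2$. Pairing $h$ with $\frac12g(\cdot-x)+\frac12g(\cdot+x)-g(x)g$, whose squared norm is $\sqrt2\omega(x)^2$, gives $|h|\le\eta\omega$. The inequality $2\sqrt2|u'(x)|^2\le\langle u,u\rangle$, applied to $h\mathbf 1_{x>0}\in H^2$, gives $|h'|\le\eta$.

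It remains to bound $K_0:=Q(0)^8=K(1-2\eta^2)^4$ from below. By \eqref{eq:poh} and Fourier inversion,
\[
\beta^2=1-\frac{K_0}5,\qquad\beta=\frac{\int_0^\infty\xi^2\tau\mu}{\int_0^\infty\tau\mu},\qquad K_0=\frac{\int_0^\infty\mu}{\int_0^\infty\tau\mu}.
\]
Consider $A(r)=\int_0^r[(\xi^2-0.44)\tau-0.1]\,d\xi$. It decreases near $0$ and near $\infty$, and its only local maximum in $(0,\infty)$ is at a point $r>3$. Since $\int_0^\infty\tau=\int_0^\infty\xi^2\tau=\pi/(2\sqrt2)$, at that point
\[
A(r)\le\frac{0.56\pi}{2\sqrt2}-\Big(\frac1r+\frac r{10}\Big)+\frac1{5r^5}+\frac{0.44}{3r^3}<0.6221-0.6324+0.0063<0.
\]
Thus $A\le0$, and $\int_0^\infty A'\mu\le0$ because $\mu$ is nonincreasing. This means that
\[
\sqrt{1-K_0/5}=\beta\le0.44+K_0/10,
\]
which forces $K_0>2.57$. The bounds on $\beta$ and $\eta$ follow from $2.57<K_0\le K<3.16$.
\end{proof}

Let $x_j=j/4$ for $0\le j\le11$, and let $e_j(x)=(1-4|x-x_j|)_+$, restricted to $[0,11/4]$. All entries of Table~\ref{tab} are upper bounds. The last two columns are defined in Section~\ref{sec:spectral}.

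\begin{table}[ht]
\[
\begin{array}{r|cc|c|cc}
j&g(x_j)&\omega(x_j)&p_j&d_j^{\rm e}&d_j^{\rm o}\\\hline
0&1&0&1.006&0.014&0.001\\
1&0.9723&0.1062&0.981&0.019&0.010\\
2&0.9019&0.2616&0.927&0.006&0.024\\
3&0.8053&0.4177&0.857&0.015&0.033\\
4&0.6952&0.5582&0.772&0.070&0.041\\
5&0.5815&0.6766&0.681&0.193&0.065\\
6&0.4713&0.7717&0.589&0.41&0.14\\
7&0.3691&0.8447&0.501&0.73&0.30\\
8&0.2781&0.8986&0.421&1.2&0.62\\
9&0.1996&0.9366&0.350&1.9&1.2\\
10&0.1341&0.9623&0.291&2.7&2.0\\
11&0.0810&0.9788&0.241&1.7&1.4
\end{array}
\]
\caption{Grid values.}\label{tab}
\end{table}

\begin{lemma}[Pointwise bounds]\label{lem:pointwise}
The following statements hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|q|^n\le\sum_jp_j^ne_j$ on $[0,11/4]$ for every $n\ge1$.
\item There is $x_*\in[9/4,11/4]$ such that $q>0>q'$ on $(0,x_*)$ and $|q|\le1/4$ on $[x_*,\infty)$.
\item $|q|,|q'|\le2e^{-|x|/\sqrt2}$ on $\R$.
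\item $\int|q|^9\le1.14$, $\int x^2|q|^9\le0.26$, $\int x^4|q|^9\le0.2$, and $|\mu''|\le0.29$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maximum of $\sqrt{1-2\eta^2}\,g+\eta\omega$ over $0\le\eta\le0.16$ is at most $(g^2+\omega^2/2)^{1/2}$. We use this bound at $x_0,x_1,x_2$. At $x_j$ with $j\ge3$, the maximum is attained for $\eta=0.16$. In all cases, the table gives $q(x_j)+0.7/128\le p_j$. Since $\widehat q\ge0$, we have $q''\ge q''(0)\ge-0.7$, so $q$ exceeds its linear interpolant by at most $0.7/128$. Moreover $q\ge-0.16$ on $[0,11/4]$, where $g>0$. This proves (a) for $n=1$, and convexity gives the general case.

Similarly, $q''''\le q''''(0)=(K_0-1)q(0)$, so $q'(x)\le q(0)(-0.6x+0.36x^3)<0$ on $(0,1]$. On $[1,11/4]$ we have $g'\le-0.188$, and on $[0,9/4]$ we have $g\ge0.199$. Since $\sqrt{1-2\eta^2}\ge0.974$, Lemma~\ref{lem:green} gives $q'<0$ and $q>0$, respectively, on these intervals. For $x\ge11/4$ we have $|q|\le|g|+0.16\le0.241$. Thus (b) holds if $x_*$ is the smaller of $11/4$ and the first positive zero of $q$.

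Since $|G|,|G'|\le\frac12e^{-|x|/\sqrt2}$, we have $|q|,|q'|\le Ne^{-|x|/\sqrt2}$ with
\[
N=K\int_0^\infty\cosh(x/\sqrt2)|q|^9dx.
\]
By (a), the integral over $[0,11/4]$ is at most $0.61$. The rest is at most $4^{-6}N\int_0^\infty q^2$. Hence $N\le1.93+0.001N$, which proves (c).

The three integrals in (d) are bounded by integrating (a) on $|x|\le11/4$ and (c) outside. Finally, $0\le\widehat q\le\tau\int q$ gives $\|q\|^2\le\frac3{8\sqrt2}(\int q)^2$, so $\int q\ge2.92$ and $|\mu''|\le3.16\cdot0.26/2.92<0.29$.
\end{proof}

\section{The spectral property}\label{sec:spectral}

Set $W=-x(Q^8)'$ and define
\begin{align*}
H(\eps)&=4\|\eps''\|^2-\int W(9\eps_1^2+\eps_2^2),\\
\mathcal C(\varphi)&=\frac{2(\varphi,L_-\Lambda Q)(\varphi,\Lambda^2Q)}{\|\Lambda Q\|^2}+\frac{2(\varphi,L_-Q')(\varphi,\Lambda(Q'))}{\|Q'\|^2}.
\end{align*}
For $\eps\in\cS$ we have $H(\eps)=2(L\eps,\Lambda\eps)$. The form $\mathcal C$ will come from the modulation of the scale and of the center.

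\begin{proposition}[Spectral property]\label{prop:spectral}
There is $c>0$ such that, if $\eps\in H^2$ and both $\eps_1$ and $\eps_2$ are orthogonal to $Q$, $\Lambda Q$ and $Q'$, then
\[
H(\eps)+\mathcal C(\eps_2)\ge c\|\eps\|_*^2,\qquad(L\eps,\eps)\ge c\|\eps\|_{H^2}^2.
\]
Moreover, $\ker L_+=\R Q'$, $L_-\ge0$ and $\ker L_-=\R Q$.
\end{proposition}

The proof uses two lemmas. With the notation $\|\varphi\|_\wedge^2=\frac1\pi\int_0^\infty|\varphi|^2d\xi$, we have
\begin{equation}\label{eq:ints}
\|\tau\|_\wedge^2=\|\xi^3\tau\|_\wedge^2=\frac3{8\sqrt2},\qquad\|\xi\tau\|_\wedge^2=\|\xi^2\tau\|_\wedge^2=\frac1{8\sqrt2},\qquad\|\tau'\|_\wedge^2=\frac5{16\sqrt2}.
\end{equation}
Lemma~\ref{lem:pointwise}(d) gives
\begin{equation}\label{eq:mu}
0\le1-\mu\le0.145\xi^2,\qquad|\mu'|\le0.29|\xi|.
\end{equation}

\begin{lemma}[The potential term]\label{lem:hardy}
If $\varphi\in H^2$ is real and orthogonal to $Q$ and $Q'$, then $\|\varphi\|_*\lesssim\|\varphi''\|$ and
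\[
\int W\varphi^2\le0.435\|\varphi''\|^2.
\]
\end{lemma}

\begin{proof}
It suffices to treat even and odd functions separately.

\step{Step 1. A pointwise bound.}
We subtract the orthogonality relation from the Fourier inversion formula and apply Cauchy--Schwarz. For $x\ge0$ this gives $\varphi(x)^2\le k(x)\|\varphi''\|^2$, where
\[
k(x)=\Big\|\frac{\cos x\xi-\tau\mu}{\xi^2}\Big\|_\wedge^2\quad(\varphi\text{ even}),\qquad k(x)=\Big\|\frac{\sin x\xi-x\xi\tau\mu}{\xi^2}\Big\|_\wedge^2\quad(\varphi\text{ odd}).
\]
If $\mu$ is replaced by $1$, the substitution $\tau=1-\xi^4\tau$ shows that these quantities equal
\[
\frac{x^3}6+\frac{g(x)-7/8}{\sqrt2}\qquad\text{and}\qquad\frac{x^3}6-\frac{xg'(x)+5x^2/8}{\sqrt2}.
\]
To restore $\mu$, expand the squares and use \eqref{eq:ints}, \eqref{eq:mu} and the one-sided bounds $\cos x\xi-\tau\le\xi^4\tau$ and $\sin x\xi-x\xi\tau\le x\xi^5\tau$. The two quantities increase by at most
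\[
\frac{0.29+3(0.145)^2}{8\sqrt2}<0.0313\qquad\text{and}\qquad\frac{0.29+(0.145)^2}{8\sqrt2}x^2\le0.028x^2.
\]
In particular, $k(x)\le x^3/6$ for $x\ge9/4$.

On $(0,\infty)$ we have $g''''=-g$ and $1-x^2/2\le g\le1$. Taylor's formula therefore gives
\[
g\le1-\frac{x^2}2+\frac{\sqrt2x^3}6-\frac{x^4}{24}+\frac{x^6}{720},\qquad-g'\le x-\frac{x^2}{\sqrt2}+\frac{x^3}6.
\]
Hence $k\le k^{\rm e}$ in the even case and $k\le k^{\rm o}$ in the odd case, where
\[
k^{\rm e}=0.12-0.353x^2+\tfrac13x^3-0.029x^4+0.001x^6,\qquad k^{\rm o}=0.3x^2-\tfrac13x^3+0.118x^4.
\]

\step{Step 2. The inner region.}
The functions $xk^{\rm e}$ and $xk^{\rm o}$ increase on $[0,11/4]$. Indeed, $(xk^{\rm o})'/x^2$ is a quadratic polynomial with negative discriminant, and
\[
(xk^{\rm e})'\ge0.12-x^2\big(1.059-\tfrac43x+0.145x^2\big).
\]
The bracket is at most $1.059-1.22x$ on $[0,0.75]$, at most $0.141$ on $[0.75,0.9]$, and negative on $[0.9,2.75]$. In each case the right side is positive.

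The numbers $d_j^\bullet$ in Table~\ref{tab} bound the polynomial integrals $\int(xk^\bullet)'e_j$, for $\bullet\in\{{\rm e},{\rm o}\}$. They satisfy
\[
\sum_jp_j^8d_j^{\rm e}<0.0671,\qquad\sum_jp_j^8d_j^{\rm o}<0.045.
\]
Since $W\ge0$ on $(-x_*,x_*)$, an integration by parts and Lemma~\ref{lem:pointwise}(a) give, for $\|\varphi''\|=1$,
\[
\int_{|x|<x_*}W\varphi^2\le2K\int_0^{x_*}xk^\bullet(-q^8)'\le2K\int_0^{11/4}(xk^\bullet)'q^8\le6.32\cdot0.0671<0.425.
\]

\step{Step 3. The outer region.}
By Lemma~\ref{lem:pointwise}(b) and (c), the remaining part is at most
\[
\frac{8K}3\int_{x_*}^\infty x^4|q|^7|q'|\le8.43\Big(0.41\cdot4^{-7}\int_{9/4}^3x^4dx+256\int_3^\infty x^4e^{-4\sqrt2x}dx\Big)<0.01.\qedhere
\]
\end{proof}

\begin{lemma}[The modulation term]\label{lem:cross}
If $\varphi\in H^2$ is real and orthogonal to $Q$, $\Lambda Q$ and $Q'$, then $\mathcal C(\varphi)\ge-\frac{32}9\|\varphi''\|^2$.
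\end{lemma}

\begin{proof}
The first term of $\mathcal C$ involves only the even part of $\varphi$, and the second only the odd part.

\step{Step 1. Odd functions.}
We have $L_-Q'=\frac89F'=\frac89(Q^{(5)}+Q')$ and $\Lambda(Q')=(xQ)''-\frac32Q'$. Since $(Q''',xQ)=\frac32\|Q'\|^2$,
\[
\mathcal C(\varphi)=\frac{16}9\frac{(\varphi'',Q''')(\varphi'',xQ)}{\|Q'\|^2}\ge\frac89\Big(\frac32-\frac{\|Q'''\|\|xQ\|}{\|Q'\|^2}\Big)\|\varphi''\|^2.
\]
By \eqref{eq:ints}, \eqref{eq:mu} and $\beta<0.7$,
\begin{gather*}
\|Q'\|\ge I(\|\xi\tau\|_\wedge-0.145\|\xi^3\tau\|_\wedge)\ge0.222I,\\
\|xQ\|\le I(\|\tau'\|_\wedge+0.29\|\xi\tau\|_\wedge)\le0.557I,\\
\|Q'''\|^2+\|Q'\|^2=\frac{I^2}\pi\int_0^\infty\xi^2\tau\mu^2\le\frac{\beta I^2}\pi\int_0^\infty\tau\mu\le\frac{0.7I^2}{2\sqrt2}.
\end{gather*}
Thus $\|Q'''\|\le0.446I$, the quotient above is less than $5.1$, and $\mathcal C(\varphi)\ge-3.2\|\varphi''\|^2$.

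\step{Step 2. Even functions.}
Define the even Schwartz functions
\[
Z(x)=\int_x^\infty yQ(y)dy,\qquad Z_F(x)=\int_x^\infty yF(y)dy,\qquad U=7Q''-2Z_F.
\]
We have $L_-\Lambda Q=4Q''''+\frac89xF'$. Modulo $Q$ and $\Lambda Q$, it follows that $L_-\Lambda Q\equiv\frac49U''$, $\Lambda^2Q\equiv(x^2Q)''$ and $Z''\equiv0$. Therefore
\[
\mathcal C(\varphi)=\frac{8(\varphi'',U)(\varphi'',x^2Q-4Z)}{9\|\Lambda Q\|^2}\ge-\frac{2\|U-x^2Q+4Z\|^2}{9\|\Lambda Q\|^2}\|\varphi''\|^2.
\]
It suffices to show that $\Sigma:=\|U-x^2Q+4Z\|^2-16\|\Lambda Q\|^2$ is nonpositive.

Put $B=\|xQ'\|^2$, $n=\int x^4Q^{10}$ and $e=(Z,Z_F)$. Note that $e\ge0$, because $\widehat Z=-\widehat Q'/\xi$ and $\widehat{Z_F}=-\widehat F'/\xi$ are nonnegative. Multiplying \eqref{eq:Q} by $x^4Q$ and the first integral by $x^4$, we get
\[
\|x^2Q''\|^2-24B+12M_Q+\|x^2Q\|^2=n,\qquad3\|x^2Q''\|^2=12B+\|x^2Q\|^2-n/5.
\]
Hence $\|x^2Q\|^2=15B-9M_Q+\frac45n$. Integration by parts and \eqref{eq:poh} also give
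\begin{gather*}
\|\Lambda Q\|^2=B-\tfrac14M_Q,\qquad(Q'',x^2Q)=M_Q-B,\qquad(Q'',Z)=-\tfrac12M_Q,\\
(Q'',Z_F)=-\tfrac18M_Q,\qquad(x^2Q,Z)=\tfrac12\|Z\|^2,\qquad\|Z\|^2=2M_Q-B+e.
\end{gather*}
The last identity follows by pairing $Z=Z_F+xQ'''-Q''$ with $Z$. It implies $B\le2M_Q+e$. Expanding the square, we find
\[
\Sigma=B-\tfrac{29}4M_Q-4e+\Sigma_1\le-\tfrac{21}4M_Q+\Sigma_1,\qquad\Sigma_1=4\|Z_F\|^2+4(Z_F,x^2Q)+\tfrac45n.
\]
By Lemma~\ref{lem:pointwise}(d) and $|q|\le1$,
\begin{gather*}
\|Z_F\|^2\le\tfrac12\|xF\|_{L^1}\|x^2F\|_{L^1}\le0.71K^{1/4},\qquad n\le0.64K^{1/4},\\
|(Z_F,x^2Q)|\le\tfrac13Q(0)\|x^4F\|_{L^1}\le0.22K^{1/4}.
\end{gather*}
Since $M_Q=\frac{8\sqrt2}5K^{1/4}$, we obtain $\Sigma_1<2M_Q$, and so $\Sigma<0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spectral}]
The first inequality follows from the two lemmas, since $9\cdot0.435<4$ and $0.435+\frac{32}9<4$.

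The function $Q$ minimizes $E$ among functions of mass $M_Q$. Hence $L_-\ge0$, and $L_+\ge0$ on $Q^\perp$. In particular, $L_-=L_++8Q^8$ is positive on odd functions. An element $\varphi$ of $\ker L_\pm$ is a Schwartz function with $(L_\pm\varphi,\Lambda\varphi)=0$. By Lemma~\ref{lem:hardy}, it vanishes if it is orthogonal to $Q$ and $Q'$. As $\ker L_+$ is orthogonal to $Q=-\frac14L_+\Lambda Q$, this determines both kernels.

If $\varphi\perp Q$ and $(L_+\varphi,\varphi)=0$, then $L_+\varphi\in\R Q$, so $\varphi$ is a combination of $\Lambda Q$ and $Q'$. Thus $(L\eps,\eps)>0$ for every $\eps\ne0$ satisfying the orthogonality conditions. Coercivity follows because the potential terms are compact on $H^2$.
\end{proof}

\section{Almost self-similar profiles and their radiation}\label{sec:profiles}

For small $a\ne0$, set
\[
\mathcal L_a=\partial_x^4+1-ia\Lambda,\qquad\Gamma(a)=e^{-\pi/(2|a|)},\qquad\psi(a)=a^{-4}\Gamma(a)^{1/2},
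\]
and let $\Gamma(0)=\psi(0)=0$. With $\Phi(\xi)=\xi^4/4+\log\xi$, we have
\begin{equation}\label{eq:ode}
e^{-i\Phi/a}\xi^{-1/2}\widehat{\mathcal L_ah}=ia\,\partial_\xi\big(e^{-i\Phi/a}\xi^{1/2}\widehat h\big),\qquad\xi>0.
\end{equation}
Consequently, the linear form
\[
\kappa_a(h)=\int_0^\infty e^{-i\Phi/a}\,\widehat h(\xi)\,\xi^{-1/2}d\xi
\]
vanishes on $\mathcal L_a\cS$. Fix $\zeta\in C_c^\infty(1,2)$ with $\int\zeta\,d\xi/\xi=1$, and let $Y_a$ be the even function with $\widehat{Y_a}=\zeta\xi^{-1/2}e^{i\Phi/a}$ for $\xi>0$. Then $\kappa_a(Y_a)=1$.

\begin{proposition}[Profiles]\label{prop:profiles}
There is a $C^2$ curve $a\mapsto P_a$ of even functions in $\cS$, defined near $0$ and with $P_0=Q$, such that
\begin{equation}\label{eq:Psi}
\Psi_a:=\mathcal L_aP_a-f(P_a)=-\kappa(a)Y_a+O(\Gamma^{1/2})\quad\text{in }\cS.
\end{equation}
The coefficient satisfies $|\kappa(a)|^2\simeq|a|\Gamma(a)$ and $|\kappa'(a)|\lesssim e^{-1/(9|a|)}$.
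\end{proposition}

\begin{proof}
\emph{Step 1. Inversion of $\mathcal L_a$.}
For even $h\in\cS$, define the even function $\mathcal R_ah$ by
\[
\widehat{\mathcal R_ah}(\xi)=\frac{e^{i\Phi(\xi)/a}}{ia\,\xi^{1/2}}\int_0^\xi e^{-i\Phi(r)/a}\big(\widehat h-\kappa_a(h)\widehat{Y_a}\big)(r)\,r^{-1/2}dr,\qquad\xi>0.
\]
The substitution $r=\xi r'$ shows that this extends to a smooth even function near $\xi=0$. It decays rapidly, since the integral over $(0,\xi)$ is minus the integral over $(\xi,\infty)$. Thus $\mathcal R_a$ and its $a$-derivatives act continuously on even Schwartz functions, with bounds polynomial in $1/|a|$. By \eqref{eq:ode},
\[
\mathcal L_a\mathcal R_ah=h-\kappa_a(h)Y_a,\qquad\mathcal R_a\mathcal L_ah=h.
\]

\step{Step 2. Uniform bounds.}
Let $X_\theta^k$ be the space of even functions $h$ with $e^{\theta x}h\in H^k$. Choose an odd $\phi\in C_c^\infty(\R)$ with $|\phi|\le3/4$ and $\phi(z)=z$ for $|z|\le1/2$. The operator
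\[
T_a=\partial_x^4+1-i\phi(ax)\partial_x-ia/2
\]
coincides with $\mathcal L_a$ for $|ax|\le1/2$. If $z=\xi+i\theta$ with $|\theta|\le1/4$, then
\[
|1+z^4|\ge\xi^4-\tfrac38\xi^2+1\ge\tfrac12\big(\xi^2+\tfrac{17}{16}\big)\ge|z|.
\]
Hence a Neumann series inverts $T_a$ on $X_\theta^0$ for small $a$. Differentiating the equation, we see that $T_a^{-1}:X_\theta^k\to X_\theta^{k+4}$ is bounded uniformly in $a$, for all $k$ and $0\le\theta\le1/4$. Each $a$-derivative costs a factor $x$. So $T_a^{-1}:X_2^k\to X_\theta^{k+4}$ is smooth in $a$ for $0\le\theta<1/4$.

The function $B_ah=(T_a-\mathcal L_a)T_a^{-1}h$ is supported in $|ax|\ge1/2$, and Step~1 gives
\begin{equation}\label{eq:split}
\mathcal R_ah=T_a^{-1}h+\mathcal R_aB_ah,\qquad\kappa_a(h)=\kappa_a(B_ah).
\end{equation}
It follows that $\kappa_a(h)$ and any given seminorm of $\mathcal R_aB_ah$, together with their first three $a$-derivatives, are
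\begin{equation}\label{eq:small}
O\big(e^{-\theta/(2|a|)}\|h\|_{X_2^k}\big)\quad\text{for all }\theta<1/4,
\end{equation}
if $k$ is large enough. Fix $k_0$ so that this holds for the $W^{3,\infty}$ norm. On $|ax|<1/2$, the function $\mathcal R_aB_ah$ solves the differential equation $\mathcal L_aw=-\kappa_a(h)Y_a$. On that interval, all its $x$-derivatives therefore obey \eqref{eq:small} with $k=k_0$.

Fix an even $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi=1$ on $[-\frac9{20},\frac9{20}]$, and set $\mathcal R_0=T_0^{-1}$. Since $2/9<1/4$, we conclude that $\chi(ax)\mathcal R_a:X_2^k\to X_{2/9}^{k+4}$ is a $C^2$ function of $a$ near $0$, for every $k\ge k_0$.

\step{Step 3. The nonlinear equation.}
The map $f$ is polynomial from $X_{2/9}^k$ to $X_2^k$. We solve
\[
h=f\big(\chi(ax)\mathcal R_ah\big)+i\nu F,\qquad(h,iQ)=0,
\]
for $(h,\nu)\in X_2^{k_0}\times\R$, near the solution $(F,0)$ at $a=0$. The linearization at that point is
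\[
(h,\nu)\mapsto\big(L\mathcal R_0h-i\nu F,\ (h,iQ)\big),
\]
a compact perturbation of the identity. On its kernel, pairing with $iQ$ gives $\nu=0$. Then $\mathcal R_0h\in i\R Q$ by Proposition~\ref{prop:spectral}, so $h\in i\R F$ and finally $h=0$. The implicit function theorem gives a $C^2$ curve $(h_a,\nu_a)$. The equation gains four derivatives, so $h_a$ is $C^2$ in every $X_2^k$.

Set $P_a=\mathcal R_ah_a$ and $\kappa(a)=\kappa_a(h_a)$. The regularity of $P_a$ and the bound on $\kappa'$ follow from \eqref{eq:split} and \eqref{eq:small}. Moreover,
\[
\Psi_a=-\kappa(a)Y_a+i\nu_aF+(\chi(ax)^9-1)f(P_a).
\]
The last term is supported in $|ax|\ge9/20$. By \eqref{eq:split} with $2/9<\theta<1/4$, it is $O(e^{-9/(10|a|)})$ in $\cS$, and $9/10>\pi/4$. Since $\mathcal L_a$ is symmetric, $(\Psi_a,iP_a)=0$, and so $|\nu_a|\lesssim|\kappa(a)|+\Gamma^{1/2}$. It remains to estimate $\kappa(a)$.

\step{Step 4. The saddle point.}
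We take $a>0$; the case $a<0$ is the complex conjugate. The functions $\widehat{h_a}$ are holomorphic for $|\operatorname{Im}\xi|<2$ and converge to $\widehat F$ uniformly on smaller strips. We move the contour defining $\kappa_a$ to the segment from $0$ to $1-i$, followed by the half-line $\{r-i:r\ge1\}$. On the half-line,
\[
\operatorname{Im}\Phi=r-r^3-\arctan(1/r)\le-\tfrac\pi4-\tfrac32(r-1),
\]
so its contribution is $O(a\Gamma^{1/2})$. On the segment,
\[
\Phi(re^{-i\pi/4})=\log r-r^4/4-i\pi/4,\qquad0<r\le\sqrt2.
\]
The real part has a single critical point, at $r=1$, with second derivative $-4$. Away from it, one integration by parts gives a contribution $O(a\Gamma^{1/2})$. By stationary phase,
\[
|\kappa(a)|=\sqrt{\pi a/2}\,\big(|\widehat F(e^{-i\pi/4})|+o(1)\big)\Gamma(a)^{1/2}.
\]
Suppose that $\widehat F(e^{-i\pi/4})=0$. As $F$ is real and even, it is then orthogonal to all solutions of $w''''+w=0$. Subtracting from $G$ the solution which agrees with it on $(0,\infty)$, we deduce from $Q=G*F$ that
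\[
e^{x/\sqrt2}|Q(x)|\le\int_x^\infty e^{y/\sqrt2}|Q(y)|^9dy\le\Big(\int_x^\infty Q^8\Big)\sup_{y\ge x}e^{y/\sqrt2}|Q(y)|.
\]
Thus $Q$ vanishes for large $x$, which is impossible for a nonzero solution of \eqref{eq:Q}.
\end{proof}

By \eqref{eq:Psi}, $\|\langle x\rangle^4\Psi_a\|_{H^1}\lesssim\psi(a)$. Differentiating \eqref{eq:Psi} at $a=0$ shows that $\partial_aP_a|_{a=0}=i\rho$, where $\rho$ is real and even and $L_-\rho=\Lambda Q$. Let $\sigma\in\cS$ be the odd solution of $L_-\sigma=-Q'$, and set
\[
c_1=(L_-\rho,\rho)>0,\qquad c_2=(L_-\sigma,\sigma)>0,\qquad\mathcal M(a)=M(P_a)+2E(P_a).
\]
Since $\mathcal M'(a)=2(\Psi_a+ia\Lambda P_a,\partial_aP_a)$, we have
\begin{equation}\label{eq:derivs}
\mathcal M'(a)=2c_1a+O(a^2),\qquad\frac d{da}(i\Lambda P_a,P_a)=2c_1+O(|a|).
\end{equation}
We write $E'(w)=w''''-f(w)$. Scaling gives $(E'(w),\Lambda w)=4E(w)$ for $w\in\cS$. In particular, $4E(P_a)=(\Psi_a,\Lambda P_a)=O(\psi)$.

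\section{The coercive local virial estimate}\label{sec:virial}

Let $u\ne0$ be a solution with mass $M_0<M_Q+\alpha_*$ and energy $E_0$, and put $E_0^+=\max\{E_0,0\}$. From now on, $o(1)$ denotes a quantity which tends to zero with $\alpha_*$, uniformly in $u$ and $t$. We work on a time interval on which
\begin{equation}\label{eq:near}
E_0\le\alpha_*\|\partial_x^2u(t)\|^2.
\end{equation}
By Lemma~\ref{lem:var} and the implicit function theorem, we can write
\[
u(t,x)=\frac{e^{i\gamma}}{\lambda^{1/2}}w\Big(t,\frac{x-X}\lambda\Big),\qquad w=R+\eps,\qquad R=P_a+iv\sigma,
\]
where $|a|+|v|+\|\eps\|_{H^2}=o(1)$ and
\begin{equation}\label{eq:orth}
(\eps,\Lambda Q)=(\eps,iQ)=(\eps,Q')=(\eps,i\Lambda R+v\sigma)=(\eps,iR')=0.
\end{equation}
Indeed, at $w=Q$ the directions $\Lambda Q,iQ,Q',i\rho,i\sigma$ give a triangular Jacobian with nonzero diagonal. The parameters $(\lambda,\gamma,X,a,v)$ depend continuously on $u(t)\in H^2$. They are $C^1$ in time because $u\in C^1(H^{-2})$. We set
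\[
\frac{ds}{dt}=\lambda^{-4},\qquad\tilde a=-\frac{\lambda_s}\lambda,\qquad\tilde v=\frac{X_s}\lambda,\qquad\cE=\|\eps\|_*^2+v^2+\lambda^4|E_0|.
\]
Since $\lambda^4E_0=E(w)$, we have $\cE=o(1)$. The equation becomes $iw_s=E'(w)+\gamma_sw-i\tilde a\Lambda w+i\tilde vw'$, that is,
\begin{equation}\label{eq:eps}
i\eps_s=\eps''''+\gamma_s\eps-i\tilde a\Lambda\eps+i\tilde v\eps'+\mathcal G,\qquad\mathcal G=\mathcal F-f(R+\eps)+f(R),
\end{equation}
where $\mathcal F=E'(R)+\gamma_sR-i\tilde a\Lambda R+i\tilde vR'-iR_s$. Put
\[
\mathrm{Mod}=|\gamma_s-1|+|\tilde a-a|+|\tilde v-v|+|a_s|+|v_s|.
\]
Using $L_-\sigma=-Q'$, we obtain, in $\cS$,
\begin{equation}\label{eq:F}
\begin{aligned}
\mathcal F={}&\Psi_a+(\gamma_s-1)Q-i(\tilde a-a)\Lambda Q+i(\tilde v-v)Q'+a_s\rho+v_s\sigma\\
&+O\big((|a|+|v|)(|v|+\mathrm{Mod})\big).
\end{aligned}
\end{equation}
We write $A\approx B$ when $A-B=o(1)\cE^{1/2}+O(\psi)$.

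\begin{lemma}[Modulation equations]\label{lem:mod}
We have $\mathrm{Mod}+\|\mathcal G\|_{L^1}\lesssim\cE^{1/2}+\psi$. The scalar products of $\eps_1$ and $\eps_2$ with $Q,\Lambda Q,Q'$ are $\approx0$, and
\[
\tilde a-a\approx\frac{(\eps_2,L_-\Lambda Q)}{\|\Lambda Q\|^2},\qquad\tilde v-v\approx-\frac{(\eps_2,L_-Q')}{\|Q'\|^2},\qquad a_s\approx v_s\approx0.
\]
Moreover,
\begin{equation}\label{eq:refined}
\partial_s(\eps,\sigma)\approx-c_2(\tilde v-v),\qquad\partial_s(\eps,\rho)=-c_1(\tilde a-a)+O(\cE+|a|\cE^{1/2}+\psi).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:orth}, five of the six scalar products are $O((|a|+|v|)\|\eps\|_*)$. For the sixth, expand the energy:
\[
\lambda^4E_0=E(R)+(E'(R),\eps)+O(\|\eps\|_*^2).
\]
By parity, $E(R)=E(P_a)+O(v^2)$. Since $E'(R)=-Q+o(1)$, we get $(\eps_1,Q)\approx0$.

For $\varphi$ in a bounded subset of $\cS$, \eqref{eq:eps} gives
\[
(i\eps_s,\varphi)=(\eps,L\varphi)+(\mathcal F,\varphi)+O\big((|a|+\cE^{1/2}+\mathrm{Mod})\cE^{1/2}\big).
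\]
Differentiating \eqref{eq:orth} shows that the left side is $o(1)(\cE^{1/2}+\mathrm{Mod}+\psi)$ for $\varphi=i\Lambda Q$, $Q$, $iQ'$, $\Lambda Q$, $Q'$. With \eqref{eq:F}, this is an almost triangular system for the five terms of $\mathrm{Mod}$. It gives the bound on $\mathrm{Mod}$ and the two quotients, as well as $c_1a_s\approx4(\eps_1,Q)$ and $c_2v_s\approx0$. The choices $\varphi=i\sigma$ and $\varphi=i\rho$ give \eqref{eq:refined}.

Finally, every term of $f(R+\eps)-f(R)-f(\eps)$ contains a factor $R$ and a factor $\eps$, up to conjugation. The remaining term satisfies $\|f(\eps)\|_{L^1}\lesssim\|\eps''\|^{7/4}\|\eps\|^{29/4}$. This proves the bound on $\mathcal G$.
\end{proof}

If \eqref{eq:near} holds up to $T_+$, then $s\to\infty$ as $t\uparrow T_+$. Otherwise $|\tilde a|\lesssim1$ would keep $\lambda$ bounded above and below. Then $T_+$ would be finite and $u$ bounded in $H^2$, which is impossible.

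\begin{proposition}[Local virial estimate]\label{prop:virial}
There are universal constants $c,C>0$ such that
\begin{equation}\label{eq:virial}
a_s\ge c\cE-C\lambda^4E_0^+-C\psi(a)^2.
\end{equation}
\end{proposition}

\begin{proof}
We differentiate $\mathcal V=2(i\Lambda R,w)-(i\Lambda R,R)$ in two ways.

\step{Step 1. Using the orthogonality conditions.}
By parity and \eqref{eq:orth}, $\mathcal V=(i\Lambda P_a,P_a)-2v(\eps,\sigma)$. Hence \eqref{eq:derivs} and Lemma~\ref{lem:mod} give
\begin{equation}\label{eq:V1}
\mathcal V_s=(2c_1+o(1))a_s+2c_2v(\tilde v-v)+o(1)\cE+O(\psi\cE^{1/2}).
\end{equation}

\step{Step 2. Using the equation.}
We have $\mathcal V_s=2(i\Lambda R_s,\eps)-2(\Lambda R,iw_s)$. For $\eps\in\cS$, the identity $(E'(w),\Lambda w)=4E(w)$ can be written as
\begin{align*}
(\Lambda R,E'(w))={}&4E(w)+(\Lambda E'(R),\eps)-2\|\eps''\|^2+\tfrac25\int|\eps|^{10}\\
&+\big(f(R+\eps)-f(R)-f(\eps),\Lambda\eps\big).
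\end{align*}
In this form it extends to $\eps\in H^2$ by density. The last three terms add up to $-\frac12H(\eps)+o(1)\|\eps\|_*^2$. For the other terms of $iw_s$, we use $(\Lambda R,R)=0$, $(\Lambda R,iR')=\frac12(R,iR')$, $(\Lambda R)'=\Lambda(R')+R'$ and $(\eps,iR')=0$. The result is
\[
\mathcal V_s=-8\lambda^4E_0+H(\eps)-\tilde v(R,iR')-2(\Lambda\mathcal F,\eps)+o(1)\cE.
\]
By parity, $(R,iR')=-(2c_2+o(1))v$. By \eqref{eq:F}, Lemma~\ref{lem:mod} and $(\eps,\Lambda Q)=0$,
\[
-2(\Lambda\mathcal F,\eps)=\mathcal C(\eps_2)+o(1)\cE+O(\psi\cE^{1/2}).
\]

\step{Step 3. Conclusion.}
Comparing with \eqref{eq:V1}, we see that the terms $2c_2v\tilde v$ cancel, and
\[
(2c_1+o(1))a_s=-8\lambda^4E_0+2c_2v^2+H(\eps)+\mathcal C(\eps_2)+o(1)\cE+O(\psi\cE^{1/2}).
\]
The forms $H$ and $\mathcal C$ are continuous for $\|\cdot\|_*$, and the orthogonality conditions of Proposition~\ref{prop:spectral} hold up to errors $\approx0$. That proposition and Young's inequality give \eqref{eq:virial}.
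\end{proof}

Define $\ell_\pm=\lambda\exp(-(\eps,\rho)/c_1\pm C_1a)$, so that $\ell_\pm=(1+o(1))\lambda$. If $C_1$ is a large constant, \eqref{eq:refined} and \eqref{eq:virial} give
\begin{equation}\label{eq:ell}
\begin{aligned}
\partial_s\log\ell_+&\ge-a-\tfrac14|a|+\cE-C\lambda^4E_0^+,\\
\partial_s\log\ell_-&\le-a+\tfrac14|a|+C\lambda^4E_0^+.
\end{aligned}
\end{equation}

\begin{lemma}[Trapping]\label{lem:trap}
There is a universal $r_0>0$ with the following property. Suppose that, at some time $t_0$,
\begin{equation}\label{eq:enter}
E_0<\tfrac14\alpha_*\|\partial_x^2u\|^2,\qquad a>0,\qquad\ell_-^4E_0^+<r_0a^2.
\end{equation}
Then \eqref{eq:near} holds on $[t_0,T_+)$ and $T_+<\infty$. For large $s$,
\begin{equation}\label{eq:trapped}
a\gtrsim\frac1{\log s},\qquad\lambda^4E_0^+\le\psi^2,\qquad a_s\ge c\cE-C\psi^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $r=\ell_-^4E_0^+/a^2$. As long as \eqref{eq:near} holds, $a>0$ and $r\le r_0$, estimates \eqref{eq:virial} and \eqref{eq:ell} give
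\[
\partial_s\log\ell_-\le-a/2,\qquad a_s\ge-C_2ra^2-C\psi^2.
\]
Hence $r_s\le-ar$ if $r_0$ is small. So $r$ and $\ell_-$ do not increase. Since $\ell_-^2\|\partial_x^2u\|=\|Q''\|+o(1)$, condition \eqref{eq:near} persists. For small $r_0$, the function $a_\flat=ae^{-C_2r}$ lies in $[a/2,a]$ and satisfies
\[
\partial_sa_\flat\ge-C\psi(a)^2\ge-a_\flat^2e^{-1/(2a_\flat)}.
\]
Thus $e^{1/(2a_\flat)}$ grows at most linearly in $s$. It follows that $a$ never vanishes, that the three conditions hold up to $T_+$, and that $a\gtrsim1/\log s$. Consequently, $\lambda\le e^{-cs/\log s}$ and $\psi^2\ge s^{-C}$ for large $s$. This gives \eqref{eq:trapped} and $T_+-t_0=\int\lambda^4ds<\infty$.
\end{proof}

\section{Control of the remainder and the mass flux}\label{sec:flux}

In this section we assume \eqref{eq:enter}, and we take $s$ so large that \eqref{eq:trapped} holds. Given a fixed integer $n\ge3$, set $\delta=a^n$ and
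\begin{gather*}
m(\xi)=\exp(-|\xi/\delta|^{1/2}),\qquad\mathcal N=\frac1{2\pi}\int m|\widehat\eps|^2,\\
\mathcal B=\|\eps\|^2-\mathcal N,\qquad\mathcal D=\frac1{2\pi}\int|\xi m'||\widehat\eps|^2.
\end{gather*}
Thus $\mathcal N$ measures the mass which the collapsing core has left behind.

\begin{lemma}[Almost monotonicity]\label{lem:N}
Whenever $\cE\le\Gamma^{1/40}$,
\[
\mathcal N_s\ge\frac a4\mathcal D-C\frac\delta a(\cE+\psi^2).
\]
\end{lemma}

\begin{proof}
The multiplier $m(D)$ commutes with $\partial_x$, so \eqref{eq:eps} gives
\[
\mathcal N_s=(\tilde a+na_s/a)\mathcal D+2(m(D)\eps,-i\mathcal G).
\]
This computation is justified in the original variables, where the remainder belongs to $C(H^2)\cap C^1(H^{-2})$. By Lemma~\ref{lem:mod}, the coefficient of $\mathcal D$ is at least $a/2$. Moreover,
\[
\|m(D)\eps\|_{L^\infty}^2\lesssim\mathcal D\int\frac{m^2}{|\xi m'|}d\xi\lesssim\delta\mathcal D.
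\]
We conclude with the bound on $\|\mathcal G\|_{L^1}$ and Young's inequality.
\end{proof}

\begin{proposition}[Size of the remainder]\label{prop:remainder}
Let $n=3$. For large $s$, we have $\cE+\mathcal B\lesssim a^{-20}\Gamma(a)$.
\end{proposition}

\begin{proof}
\emph{Step 1. A coercive functional.}
Set $\mathcal H=M_0-\mathcal M(a)-\mathcal N$. We expand $M(w)+2E(w)=M_0+2\lambda^4E_0$ around $R$. We have
\[
E'(R)+R=\Psi_a+ia\Lambda R-ivR'+O\big((|a|+|v|)|v|\big),
\]
so by \eqref{eq:orth} the term linear in $\eps$ is $o(1)\cE+O(\psi\cE^{1/2})$. By parity, $M(R)+2E(R)=\mathcal M(a)+(c_2+o(1))v^2$. Therefore
\[
\mathcal H=-2\lambda^4E_0+c_2v^2+(L\eps,\eps)-\mathcal N+o(1)\cE+O(\psi\cE^{1/2}).
\]
Split $\eps=\eps_{\rm lo}+\eps_{\rm hi}$ with a sharp cutoff at $|\xi|=\sqrt\delta$. By Cauchy--Schwarz, $\|\eps_{\rm lo}\|_{L^\infty}^2\lesssim\sqrt\delta\,\mathcal B$. On the Fourier support of $\eps_{\rm hi}$ we have $m=o(1)$. Hence
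\[
(L\eps,\eps)-\mathcal N=\|\eps_{\rm lo}''\|^2+((1-m(D))\eps_{\rm lo},\eps_{\rm lo})+(L\eps_{\rm hi},\eps_{\rm hi})+o(1)\mathcal B.
\]
The function $\eps_{\rm hi}$ satisfies the conditions of Proposition~\ref{prop:spectral} up to errors $o(1)(\cE+\mathcal B)^{1/2}+O(\psi)$. Using also \eqref{eq:trapped}, we get
\begin{equation}\label{eq:H}
c(\cE+\mathcal B)-C\psi^2\le\mathcal H\le C(\cE+\mathcal B+\psi^2).
\end{equation}

\step{Step 2. Dissipation.}
Suppose that $\cE\le\Gamma^{1/40}$. By \eqref{eq:derivs}, \eqref{eq:trapped} and Lemma~\ref{lem:N},
\[
\mathcal H_s\le-ca(\cE+\mathcal D)+Ca\psi^2.
\]
Since $1-m\lesssim|\xi m'|+(\xi/\delta)^4$, we have $\mathcal B\lesssim\mathcal D+a^{-12}\cE$. Thus
\begin{equation}\label{eq:Hs}
\mathcal H_s\le-ca^{13}\mathcal H+Ca\psi^2.
\end{equation}
Under the same assumption, Lemma~\ref{lem:mod} shows that the logarithmic $s$-derivatives of $a$, $\Gamma$ and $\psi$ are $O(\Gamma^{1/100})$. They are negligible compared with $a^{13}$.

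\step{Step 3. Bootstrap.}
There is a time $s_1$ at which $\cE\le\Gamma^{1/2}$. Otherwise \eqref{eq:trapped} would give $a_s\gtrsim\Gamma^{1/2}$ for all large $s$, and $a$ could not remain small. At $s_1$, the inequality $1-m\le|\xi/\delta|^{1/2}$ gives
\[
\mathcal B\le\delta^{-1/2}\|\eps\|^{7/4}\|\eps''\|^{1/4}\le a^{-3/2}\Gamma^{1/16},
\]
so $\mathcal H<\Gamma^{1/20}$. By \eqref{eq:Hs}, this inequality persists as long as $\cE\le\Gamma^{1/40}$. By \eqref{eq:H}, it implies $\cE\lesssim\Gamma^{1/20}$. Both bounds therefore hold for all $s\ge s_1$.

Finally, $y=a^{12}\mathcal H/\psi^2$ satisfies $y_s\le a^{13}(C-cy)$ wherever $y\ge0$. Since $\int^\infty a^{13}ds=\infty$, we have $y\lesssim1$ for large $s$, and \eqref{eq:H} concludes the proof.
\end{proof}

We next show that the source $\kappa Y_a$ forces a loss of mass which the remainder cannot cancel.

\begin{proposition}[The sharp law for the speed]\label{prop:law}
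As $s\to\infty$, we have $a(s)\sim\dfrac\pi{2\log s}$.
\end{proposition}

\begin{proof}
We now take $n=23$. Lemma~\ref{lem:N} and Proposition~\ref{prop:remainder} give
\begin{equation}\label{eq:N2}
\mathcal N_s\ge\frac a4\mathcal D-Ca^2\Gamma.
\end{equation}
The change of $n$ multiplies $1-m$ by at most $a^{-10}$. So we still have $M_0-\mathcal N=\mathcal M(a)+O(a^{-C}\Gamma)$.

\step{Step 1. The radiated amplitude.}
Let $\vartheta(\xi)=\chi(\delta\xi)-\chi(\xi/\delta)$, with $\chi$ as in Section~\ref{sec:profiles}, and set
\[
J=\kappa_a(\vartheta(D)\eps).
\]
Since $\delta\lesssim|\xi|\lesssim\delta^{-1}$ on the support of $\vartheta$, we have $|J|\le a^{-C}\Gamma^{1/2}$. We differentiate $J$ using \eqref{eq:eps}. The terms in which $\eps$ is multiplied by $\gamma_s-1$, $\tilde a-a$, $\tilde v$ or $a_s$ are $O(a^{-C}\Gamma)$. Hence
\[
iJ_s=\kappa_a(\vartheta(D)\mathcal L_a\eps)+\kappa_a(\vartheta(D)\mathcal G)+O(a^{-C}\Gamma).
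\]
By \eqref{eq:ode}, the first term has modulus at most
\[
a\int_0^\infty|\vartheta'||\widehat\eps|\,\xi^{1/2}d\xi\lesssim a\mathcal D^{1/2}+a\delta^2\|\eps''\|.
\]
For the second term, write $\mathcal G=-\kappa Y_a-f(\eps)+\mathcal G_1$. The first part contributes exactly $-\kappa$, because $\vartheta=1$ on $[1,2]$. The second contributes $O(\delta^{-1/2}\cE^{7/8})$. By \eqref{eq:Psi} and \eqref{eq:F},
\[
\|\langle x\rangle^j\mathcal G_1\|_{L^1}\le C_j(\cE^{1/2}+\psi)\le C_j'a^{-10}\Gamma^{1/2}\quad\text{for every }j.
\]
Integrating by parts $j\ge1$ times with $e^{-i\Phi/a}=ia\tau\xi\partial_\xi e^{-i\Phi/a}$, we get
\[
|\kappa_a(\vartheta(D)\mathcal G_1)|\le C_ja^j\|\langle x\rangle^j\mathcal G_1\|_{L^1}.
\]
The constant is independent of $\delta$, since the functions $(\xi\partial_\xi)^l\vartheta$ are bounded uniformly in $\delta$. Taking $j=11$, we conclude that
\[
J_s=i\kappa+O(a\mathcal D^{1/2}+a\Gamma^{1/2}).
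\]
The bounds on $\kappa$ and $\kappa'$ in Proposition~\ref{prop:profiles} now give
\begin{equation}\label{eq:J}
\partial_s\operatorname{Im}(\overline\kappa J)\ge ca\Gamma-Ca^2\mathcal D.
\end{equation}

\step{Step 2. Integration.}
Set $\mathcal J=M_0-\mathcal N-\operatorname{Im}(\overline\kappa J)$. By \eqref{eq:N2} and \eqref{eq:J},
\[
\mathcal J_s\le-ca\Gamma(a),\qquad\mathcal J=\mathcal M(a)+O(a^{-C}\Gamma).
\]
By \eqref{eq:derivs}, we may write $\mathcal J=\mathcal M(\bar a)$ with $\bar a=a+O(a^{-C}\Gamma)$, and then $\bar a_s\le-c\Gamma(\bar a)$. Thus $\partial_s(1/\Gamma(\bar a))\gtrsim1$, and $1/\Gamma(a)\gtrsim s$ for large $s$.

On the other hand, \eqref{eq:trapped} gives $a_s\ge-Ca^{-8}\Gamma$. Hence $\partial_s(a^{10}/\Gamma)\le C$, and $1/\Gamma(a)\lesssim s(\log s)^{10}$. Taking logarithms in the two bounds, we obtain $\pi/(2a)=\log s+O(\log\log s)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

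\begin{proof}[Proof of Theorem~\ref{thm:main}]
Steps 1 and 2 show that \eqref{eq:enter} implies blow-up in the log-log regime.

\step{Step 1. The rate.}
Assume \eqref{eq:enter}, so that $T=T_+<\infty$. By Lemma~\ref{lem:mod} and Propositions~\ref{prop:remainder} and~\ref{prop:law}, we have $a\to0$, $\cE\to0$, $\tilde a\sim a$ and $a_s/a^2\to0$. In particular, $\lambda^2\|\partial_x^2u\|=\|w''\|\to\|Q''\|$. Moreover, $\partial_s(\lambda^4/a)\sim-4\lambda^4$, so
\[
T-t=\int_s^\infty\lambda^4ds'\sim\frac{\lambda^4}{4a},\qquad-\log\lambda\sim\frac{\pi s}{2\log s}.
\]
It follows that $\log|\log(T-t)|\sim\log s$, and
\[
\lambda^4\sim4a(T-t)\sim\frac{2\pi(T-t)}{\log|\log(T-t)|}.
\]
This is \eqref{eq:loglog}. The center converges because $|X_s|\lesssim\lambda$ is integrable in $s$.

\step{Step 2. The strong limit.}
Let $\tilde u=\lambda^{-1/2}e^{i\gamma}\eps((\cdot-X)/\lambda)$ and $z(t)=e^{it\partial_x^4}\tilde u(t)$. Since $R\to Q$ in $\cS$ and $\|\eps\|_*\to0$, we have $\|z(t)\|^2\to M_0-M_Q$. By \eqref{eq:eps},
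\[
\|\partial_s\widehat z\|_{L^\infty}\le\lambda^{1/2}\|\mathcal G\|_{L^1}.
\]
Fix $t_1$ close to $T$, with rescaled time $s_1$. Let $\Pi$ be the multiplier with symbol $m(\lambda(t_1)\xi)$, where $\delta=a(t_1)^3$. For $t\ge t_1$,
\[
\|\Pi(z(t)-z(t_1))\|\lesssim\int_{s_1}^\infty\Big(\frac{\lambda(s)}{\lambda(s_1)}\Big)^{1/2}\|\mathcal G\|_{L^1}ds\lesssim\sup_{s\ge s_1}\frac{\|\mathcal G\|_{L^1}}a.
\]
Also $\|(1-\Pi)z(t_1)\|^2\le\mathcal B(t_1)$. Both bounds tend to zero as $t_1\uparrow T$, by Proposition~\ref{prop:remainder}. Hence $(z(t)-z(t_1),z(t_1))\to0$ uniformly in $t\ge t_1$. As $\|z(t)\|$ converges, $z$ is Cauchy in $L^2$. Thus $\tilde u(t)$ has a limit $u^*$, which proves \eqref{eq:profile}.

\step{Step 3. Negative energy.}
If $E_0<0$, then \eqref{eq:near} holds at all times, and \eqref{eq:enter} reduces to $a>0$. Suppose that $a\le0$ for all $s\ge0$. Then \eqref{eq:ell} gives
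\[
\partial_s\log\ell_+\ge\cE\gtrsim|E_0|\ell_+^4,
\]
so $\lambda$ is unbounded. This contradicts $\lambda^4|E_0|=|E(w)|\lesssim1$. Hence \eqref{eq:enter} holds at some time, and $u$ blows up in the log-log regime. The solution $\overline{u(-t)}$ has the same mass and energy, which gives the backward statement in (i).

\step{Step 4. The dichotomy.}
Let $T_+<\infty$. Near $T_+$, the first inequality of \eqref{eq:enter} holds, and so does \eqref{eq:near}. If $u$ is not in the log-log regime, then \eqref{eq:enter} never holds, and therefore $a\lesssim\lambda^2(E_0^+)^{1/2}$. Since $\lambda^4E_0^+=o(1)$, \eqref{eq:ell} gives $\partial_s\log\ell_+\ge-C\lambda^2(E_0^+)^{1/2}$, that is,
\[
\partial_t(\ell_+^2)\ge-C(E_0^+)^{1/2}.
\]
As $\ell_+\to0$ at $T_+$, we obtain $\lambda^2\lesssim(E_0^+)^{1/2}(T_+-t)$. This forces $E_0>0$ and proves (ii).

\step{Step 5. Stability.}
The last bound is incompatible with \eqref{eq:loglog}. Hence $u$ blows up in the log-log regime if and only if \eqref{eq:enter} holds at some time $t_0<T_+$. This is an open condition on $u(t_0)$, so (iii) follows from the continuity of the flow.
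\end{proof}

\section{Sharpness of the critical mass}\label{sec:sharp}

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
By \eqref{eq:poh}, $E(cQ)=\frac18(c^2-c^{10})M_Q$. If $1<c^2<1+\alpha_*/M_Q$, then $cQ$ belongs to the open set
\[
\{u_0\in H^2(\R):E(u_0)<0,\ M(u_0)<M_Q+\alpha_*\},
\]
to which Theorem~\ref{thm:main}(i) applies. Letting $c\downarrow1$ gives blow-up data which converge to $Q$ in $H^2$. On the other hand, solutions of mass less than $M_Q$ are global by \eqref{eq:GN}.
\end{proof}

\end{document}
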